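\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\calD}{\mathscr{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
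\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Jacobians and sums of two Jacobians]{Continuous functions that are not Jacobians, and sums of two Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that the number of Jacobians needed to represent every element of the Hardy space $\calH^1(\R^N)$, or of $L^p(\R^N)$ with $1<p<\infty$, is exactly two. For each $N\geq2$ we construct a continuous function $f$, with compact support and zero integral, for which
$$\det\nabla u=f$$
has no solution in $W^{1,N}_{loc}(\R^N,\R^N)$. This answers a question of Coifman, Lions, Meyer and Semmes in the negative, and disproves Iwaniec's conjecture on the Jacobian for every dimension and exponent. On the other hand, every element of these spaces is the sum of the Jacobians of two maps in the natural homogeneous Sobolev space. Both results come from the linearized equation. It is the divergence-type equation of a system of vector fields which is elliptic exactly where the Jacobian does not vanish.
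\end{abstract}

\maketitle

\section{Introduction}

The equation
\begin{equation}\label{eq.div}
\diver v=F
\end{equation}
is underdetermined, and it often has better solutions than the one given by the Laplacian. J.~Bourgain and H.~Brezis \cite{BB} proved that on the torus $\mathbb{T}^N$ it has a continuous solution for every $F\in L^N$ of mean zero. T.~De Pauw and W.~Pfeffer \cite{PP} then described the full range of the divergence on continuous vector fields in $\R^N$. L.~Moonens and T.~Picon \cite{MP} obtained a local description of the same kind for
\begin{equation}\label{eq.divL}
\diver_{\calL^*}v:=L_1^*v^1+\dots+L_n^*v^n=F,
\end{equation}
where $\calL=\{L_1,\dots,L_n\}$, $n\geq2$, is an elliptic system of smooth, linearly independent complex vector fields.

Here we consider the range problem for the nonlinear counterpart of these equations, the prescribed Jacobian equation
\begin{equation}\label{eq.J}
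Ju:=\det\nabla u=f,\qquad u:\R^N\to\R^N,\quad N\geq2.
\end{equation}
Its linearization at the identity is \eqref{eq.div}, and its linearization at any other map is of the form \eqref{eq.divL}. Indeed, if $u$ is Lipschitz, the vector fields
\begin{equation}\label{eq.system}
L_i:=\sum_{k=1}^N(\cof\nabla u)_{ik}\,\partial_{x_k},\qquad i=1,\dots,N,
\end{equation}
are divergence free by Piola's identity, and
$$
\frac{d}{dt}\Big|_{t=0}J(u+tv)=\cof\nabla u:\nabla v=-\diver_{\calL^*}v.
$$
The system \eqref{eq.system} is elliptic exactly where $Ju\neq0$. Ellipticity therefore cannot be imposed as a hypothesis in \eqref{eq.J}, because it is decided by the datum.

Put $s_*:=N^2/(N+1)$. For $u\in W^{1,s}_{loc}$ with $s>s_*$, we understand $Ju$ as the distribution $\varphi\mapsto-\int u^1L_1\varphi$. When $s\geq N$ this is the function $\det\nabla u$. Let $\calH^p(\R^N)$ be the real Hardy space, which is $L^p(\R^N)$ for $p>1$, and let $\dot W^{1,r}$ be the space of maps $u\in W^{1,r}_{loc}(\R^N,\R^N)$ with $\nabla u\in L^r(\R^N)$. The natural setting for \eqref{eq.J} is given by the following theorem. It combines the work of R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes \cite{CLMS}, which followed S.~M\"uller's $L\log L$ estimate \cite{Mu1}, with that of T.~Hyt\"onen \cite{Hy}.

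\begin{theorem}\label{thm.known}
For $N/(N+1)<p<\infty$, the Jacobian maps $\dot W^{1,Np}$ into $\calH^p(\R^N)$. If $p\geq1$, every $f\in\calH^p(\R^N)$ is the sum of an infinite series $\sum_jJu_j$ with $\sum_j\|\nabla u_j\|_{Np}^N\leq C\|f\|_{\calH^p}$.
\end{theorem}

Coifman, Lions, Meyer and Semmes asked whether one term is enough, and in particular whether $J:\dot W^{1,2}\to\calH^1(\R^2)$ is onto. T.~Iwaniec \cite{Iw} conjectured that $J:\dot W^{1,Np}\to\calH^p(\R^N)$ is onto, and even has a continuous right inverse, for all $N\geq2$ and $1\leq p<\infty$.

To the best of our knowledge, surjectivity has not been decided for any such pair $(N,p)$. S.~Lindberg \cite{Li} proved by a scaling argument that it fails if $\dot W^{1,Np}$ is replaced by the inhomogeneous Sobolev space. A.~Guerra, L.~Koch and S.~Lindberg obtained generic non-existence for the Dirichlet problem \cite{GKL1}, and showed that surjectivity on $\R^N$ is equivalent to solvability with an a priori estimate \cite{GKL2}. For $p=\infty$, D.~Burago and B.~Kleiner \cite{BK} and C.~McMullen \cite{McM} found positive bounded data without bi-Lipschitz solutions, and J.~Tak\'a\v{c} \cite{Ta} proved that even absolutely convergent series of Jacobians of Lipschitz maps do not exhaust $L^\infty$. In the other direction, smooth data of either sign admit smooth local solutions \cite{DM,CDK}. For $s<N$ the \emph{pointwise} equation $\det\nabla u=f$, which then differs from the distributional one, is solvable in $W^{1,s}$ by convex integration \cite{KRW}.

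Our first main result shows that surjectivity fails in all cases, for a local reason, and already for continuous data.

\begin{theorem}\label{thm.one}
Let $N\geq2$.
\begin{enumerate}
\item[(i)] There exists $f\in C_c(\R^N)$ with $\int f=0$ such that \eqref{eq.J} has no solution in $W^{1,s}_{loc}(\R^N,\R^N)$, for any $s>s_*$. In particular, $J:\dot W^{1,Np}\to\calH^p(\R^N)$ is not surjective for any $N/(N+1)<p<\infty$.
\item[(ii)] Let $N/(N+1)<p<\infty$. For every $f$ outside a meagre subset of $\calH^p(\R^N)$, the equation \eqref{eq.J} has no solution in $W^{1,s}(U,\R^N)$, for any nonempty open set $U$ and any $s>s_*$.
\end{enumerate}
\end{theorem}

The second one replaces the infinite series of Theorem~\ref{thm.known} by two terms. By Theorem~\ref{thm.one}, this number is optimal.

\begin{theorem}\label{thm.two}
Let $N\geq2$ and $N/(N+1)<p<\infty$. For every $f\in\calH^p(\R^N)$ there exist $u,v\in\dot W^{1,Np}$ such that
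$$
f=Ju+Jv,\qquad\|\nabla u\|_{Np}^N+\|\nabla v\|_{Np}^N\leq C(N,p)\,\|f\|_{\calH^p}.
$$
\end{theorem}

Let us describe the ideas. Suppose that we add to $f$ a fast oscillation of small amplitude $\sigma$, whose frequencies point in many directions. Where $f$ is small, some of these directions are almost characteristic for \eqref{eq.system}, whichever solution $u$ is chosen. As a result the oscillation costs an energy of order $\sigma^2/|f|$. Repeating this at finer and finer scales makes the values of the datum perform a bounded random walk starting at $0$. The total cost is unbounded because $1/|t|$ is not integrable at the origin. With two Jacobians, on the contrary, ellipticity can be restored. We add to both maps the same large piecewise affine map, with invertible gradient, whose own Jacobian cancels in the difference $Ju-Jv$.

Data oscillating at separated scales go back to \cite{BK,McM}, and the use of the minimal energy together with Baire's theorem follows \cite{GKL1,GKL2}. Piecewise affine maps with invertible gradient and zero boundary values are familiar in the theory of differential inclusions \cite{CP,DMP}. We also use Lipschitz truncation in the manner of \cite{AF}. Our counterexample changes sign in an essential way, and we claim nothing about a single Jacobian with positive datum.

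The paper is divided as follows. Section~\ref{sec.ell} measures the degeneration of the system \eqref{eq.system}, and Section~\ref{sec.osc} turns this into a lower bound for the energy. Theorem~\ref{thm.one} is proved in Section~\ref{sec.one}. In Section~\ref{sec.fold} we construct, in any bounded open set, a system of the form \eqref{eq.system} for which \eqref{eq.divL} is solvable with uniform bounds. Theorem~\ref{thm.two} is proved in Section~\ref{sec.two}. The Appendix contains a decomposition of $\calH^p$ used there.

\medskip

\textbf{Notations.} All functions are real or vector valued. The rows of $\nabla u$ are the gradients of the components $u^1,\dots,u^N$. For matrices, $A:B$ is the Euclidean scalar product, $|A|$ is the associated norm, and $\cof A$ is the matrix of cofactors. We write $|E|$ for the Lebesgue measure of $E$, $\one_E$ for its indicator function, $\ell(Q)$ for the side of a cube $Q$, and $\calM$ for the Hardy--Littlewood maximal operator. Integrals over $\Sph$ refer to the rotation invariant probability measure. We use two classical facts, valid in any open set for $s>s_*$.
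\begin{enumerate}
\item[(J1)] If $u_j\rightharpoonup u$ weakly in $W^{1,s}_{loc}$, then $Ju_j\to Ju$ in $\calD'$ (see \cite{Ba,DMu}).
\item[(J2)] If $u\in W^{1,s}_{loc}$ and $Ju\in L^1_{loc}$, then $Ju=\det\nabla u$ a.e.\ (see \cite{Mu2}; this is only needed when $s<N$).
\end{enumerate}

\section{Ellipticity and its degeneration}\label{sec.ell}

At a point where $\nabla u=A$, the symbol of the system \eqref{eq.system} is $\xi\mapsto(\cof A)\xi$. Solving the linearized equation for a wave of direction $\xi$ costs an energy $|(\cof A)\xi|^{-2}$. We estimate the mean of this cost.

\begin{lemma}\label{lem.mean}
There exists $c_0=c_0(N)>0$ such that, for all $M\geq1$ and $|A|\leq M$, one has:
$$
\int_{\Sph}\frac{d\xi}{|(\cof A)\xi|^2}\geq\frac{c_0M^{2-N}}{|\det A|}.
$$
If $\det A=0$, this means that the integral is infinite.
\end{lemma}

\begin{proof}
Let $\alpha_1\geq\dots\geq\alpha_N$ be the singular values of $A$. Those of $\cof A$ are the products of $N-1$ of them, the two largest being
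$$
\beta:=\alpha_1\cdots\alpha_{N-2}\,\alpha_{N-1},\qquad\beta':=\alpha_1\cdots\alpha_{N-2}\,\alpha_N.
$$
Hence there is a unit vector $e$ such that $|(\cof A)\xi|^2\leq\beta^2(\xi\cdot e)^2+\beta'^2$ on $\Sph$. Choose $c_0$ so that the band $\{|\xi\cdot e|\leq t\}$ has measure at least $2c_0t$ for $0<t\leq1$. The integral is then at least $2c_0t/(\beta^2t^2+\beta'^2)$.

If $\det A=0$, then $\beta'=0$ and we let $t\to0$. Otherwise we take $t=\beta'/\beta$ and obtain the lower bound $c_0/(\beta\beta')$. Finally $\beta\beta'=\alpha_1\cdots\alpha_{N-2}|\det A|\leq M^{N-2}|\det A|$.
\end{proof}

Finitely many directions detect this singularity to any prescribed accuracy.

\begin{corollary}\label{cor.finite}
Given $M\geq1$ and $\tau>0$, there exist $\eta>0$ and unit vectors $\xi_1,\dots,\xi_m$, no two of which are parallel, such that
\begin{equation}\label{eq.finite}
\frac1m\sum_{i=1}^m\frac1{|(\cof A)\xi_i|^2+\eta}\geq\frac{c_0M^{2-N}}{|\det A|+\tau}\qquad\text{whenever }|A|\leq M.
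\end{equation}
\end{corollary}

\begin{proof}
The continuous functions
$$
A\mapsto\int_{\Sph}\frac{d\xi}{|(\cof A)\xi|^2+\eta}-\frac{c_0M^{2-N}}{|\det A|+\tau}
$$
increase as $\eta$ decreases to $0$. By Lemma~\ref{lem.mean}, their limit is strictly positive at each point of the compact set $\{|A|\leq M\}$. So one of them is strictly positive on this whole set, and we fix the corresponding $\eta$.

Take an equidistributed sequence $(\xi_i)$ in $\Sph$ with no two terms parallel. As $m\to\infty$, the left side of \eqref{eq.finite} converges to the integral above. The convergence is uniform on $\{|A|\leq M\}$ by equicontinuity, so \eqref{eq.finite} holds for large $m$.
\end{proof}

\section{Oscillating data and their energy}\label{sec.osc}

In this section we fix $s>1$ and an open cube $Q$, and we let
$$
W(A):=(1+|A|^2)^{s/2}.
$$
The important point in the next statement is that $\kappa$ does not depend on $\tau$.

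\begin{proposition}\label{prop.gain}
For every $M\geq1$ there exists $\kappa=\kappa(N,s,M)>0$ with the following property. Given $\tau>0$, one can find $\delta>0$ and a bounded continuous function $\omega$ on $\R^N$ such that:
\begin{enumerate}
\item[(a)] $\omega(\lambda\,\cdot)\to0$ and $\omega(\lambda\,\cdot)^2\to1$ weakly$^*$ in $L^\infty$ as $\lambda\to\infty$;
\item[(b)] if $\|\sigma\|_{L^\infty(Q)}\leq\delta$, $\lambda_j\to\infty$, $u_j\rightharpoonup u$ in $W^{1,s}(Q,\R^N)$ and
\begin{equation}\label{eq.osc}
\det\nabla u_j=\det\nabla u+\sigma\,\omega(\lambda_j\,\cdot)\qquad\text{a.e.\ in }Q,
\end{equation}
then for every measurable set $E\subseteq\{x\in Q:|\nabla u(x)|\leq M\}$ one has:
$$
\liminf_j\int_EW(\nabla u_j)\geq\int_EW(\nabla u)+\kappa\int_E\frac{\sigma^2}{|\det\nabla u|+\tau}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\eta$ and $\xi_1,\dots,\xi_m$ from Corollary~\ref{cor.finite}, and define
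$$
e_i(x):=\sqrt2\cos(\xi_i\cdot x),\qquad\omega:=m^{-1/2}\sum_{i=1}^me_i.
$$
Since $\xi_i\neq\pm\xi_l$ for $i\neq l$, the Riemann--Lebesgue lemma gives, as $\lambda\to\infty$:
\begin{equation}\label{eq.orth}
e_i(\lambda\,\cdot)\to0,\qquad e_i(\lambda\,\cdot)^2\to1,\qquad e_i(\lambda\,\cdot)\,e_l(\lambda\,\cdot)\to0\quad(i\neq l)
\end{equation}
weakly$^*$ in $L^\infty$. This proves (a).

To prove (b), write $A:=\nabla u$, $B_j:=\nabla u_j-\nabla u$ and $\omega_j:=\omega(\lambda_j\,\cdot)$. Introduce the bounded functions
$$
h_i:=\frac{m^{-1/2}\,\sigma\one_E}{|(\cof A)\xi_i|^2+\eta},
$$
together with
$$
H_j:=\sum_{i=1}^mh_i\,e_i(\lambda_j\,\cdot),\qquad P_j:=\sum_{i=1}^mh_i\,e_i(\lambda_j\,\cdot)\,\big((\cof A)\xi_i\big)\otimes\xi_i.
$$
These vanish outside $E$. Choose $\delta=\delta(N,M,m,\eta)$ so small that $|\sigma\omega_j|$, $|H_j|$ and $|P_j|$ are all at most $1$. By \eqref{eq.orth} we have:
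\begin{equation}\label{eq.I}
\lim_j\int_E\sigma\omega_jH_j=I:=\frac1m\sum_{i=1}^m\int_E\frac{\sigma^2}{|(\cof A)\xi_i|^2+\eta},
\end{equation}
and
\begin{equation}\label{eq.P}
\lim_j\int_E|P_j|^2=\sum_{i=1}^m\int_Eh_i^2\,|(\cof A)\xi_i|^2\leq I.
\end{equation}

\begin{claim}\label{cl.proj}
One has $\int_E(H_j\cof A-P_j):B_j\to0$.
\end{claim}

Indeed, $\cof A-((\cof A)\xi_i)\otimes\xi_i$ is the sum of the matrices $((\cof A)\zeta)\otimes\zeta$, where $\zeta$ runs through an orthonormal basis of $\xi_i^\perp$. The integral in the claim is thus a finite sum of terms
$$
\int_Eh_i\,\big((\cof A)\zeta\big)\cdot\big(e_i(\lambda_j\,\cdot)B_j\zeta\big),\qquad\zeta\perp\xi_i.
$$
Since $\partial_\zeta e_i=0$, we have $e_i(\lambda_j\,\cdot)B_j\zeta=\partial_\zeta[e_i(\lambda_j\,\cdot)(u_j-u)]$. This sequence is bounded in $L^s(Q)$, and it tends to $0$ in $\calD'(Q)$ by Rellich's theorem. Hence it tends weakly to $0$ in $L^s(Q)$. As $h_i\cof A$ is bounded, the claim follows.

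\smallskip

Now let $\rho(B):=\min\{|B|^2,|B|\}$. There is $C_1=C_1(N,M)$ such that
\begin{equation}\label{eq.rem}
|\sigma\omega_j-\cof A:B_j|\leq C_1\rho(B_j)\qquad\text{a.e.\ in }E.
\end{equation}
Where $|B_j|\leq1$, this follows from \eqref{eq.osc} by expanding $\det(A+B_j)$. Where $|B_j|>1$, it follows from $|\sigma\omega_j|\leq1$ and $|A|\leq M$. Distinguishing the same two cases and using $|P_j|\leq1$, we also get $P_j:B_j\leq\frac14|P_j|^2+\rho(B_j)$. Together with \eqref{eq.rem} and Claim~\ref{cl.proj}, this yields:
\begin{align*}
\int_E\sigma\omega_jH_j&\leq\int_EP_j:B_j+C_1\int_E\rho(B_j)+o(1)\\
&\leq\frac14\int_E|P_j|^2+(1+C_1)\int_E\rho(B_j)+o(1).
\end{align*}
From \eqref{eq.I}, \eqref{eq.P} and \eqref{eq.finite} we deduce:
\begin{equation}\label{eq.rho}
(1+C_1)\liminf_j\int_E\rho(B_j)\geq\frac34I\geq\frac34c_0M^{2-N}\int_E\frac{\sigma^2}{|\det A|+\tau}.
\end{equation}

Finally, the Hessian of $W$ is positive definite everywhere. So there is $c_1=c_1(N,s,M)>0$ such that, on $E$:
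$$
W(A+B_j)\geq W(A)+DW(A):B_j+c_1\rho(B_j).
$$
This is Taylor's formula where $|B_j|\leq1$, and it extends to larger $B_j$ by convexity. The integral over $E$ of the linear term tends to $0$. In view of \eqref{eq.rho}, assertion (b) holds with $\kappa:=3c_0c_1M^{2-N}/(4+4C_1)$.
\end{proof}

\section{Towards Theorem~\ref{thm.one}}\label{sec.one}

\subsection{The minimal energy}
From now on we assume $s>s_*$.

\begin{definition}
Given an open cube $Q$ and $f\in\calD'(Q)$, let $S(f)$ be the set of all $u\in W^{1,s}(Q,\R^N)$ with $Ju=f$ in $Q$. The \emph{minimal energy} of $f$ is
$$
\calE^s_Q(f):=\inf_{u\in S(f)}\int_Q(1+|\nabla u|^2)^{s/2},
$$
with the convention $\inf\emptyset=+\infty$.
\end{definition}

\begin{remark}\label{rmk.lsc}
The minimal energy is nondecreasing in $s$ and in $Q$. By weak compactness and (J1), if $f_j\to f$ in $\calD'(Q)$ then $\calE^s_Q(f)\leq\liminf_j\calE^s_Q(f_j)$.
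\end{remark}

The following proposition shows that no pointwise bound on the datum controls its minimal energy.

\begin{proposition}\label{prop.blowup}
Let $\chi\in C_c(Q)$ satisfy $0\leq\chi\leq1$ and $\chi\not\equiv0$, and let $\mathcal{K}:=\{f\in C_c(Q):|f|\leq\chi\}$. Then $\sup_{f\in\mathcal{K}}\calE^s_Q(f)=+\infty$.
\end{proposition}

\begin{proof}
Fix $\Lambda\geq1$. Put $M:=\Lambda^{1/s}$, and let $\kappa$ be given by Proposition~\ref{prop.gain}. Next choose $\tau>0$ so small that
$$
\kappa\log(1+1/\tau)\geq2\Lambda.
$$
Let $\delta$ and $\omega$ correspond to this $\tau$. Decreasing $\delta$, we may assume that $\delta\|\omega\|_\infty\leq\min\{1,\tau/2\}$.

Let $\Phi\geq0$ be the even function defined by
$$
\Phi(0)=\Phi'(0)=0,\qquad\Phi''(t)=\frac{\kappa}{|t|+\tau}.
$$
Since $\Phi'$ is concave on $[0,1]$ and $\Phi'(1)\geq2\Lambda$, we have:
\begin{equation}\label{eq.Phi1}
\Phi(t)\geq\Lambda t^2\qquad\text{for }|t|\leq1.
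\end{equation}
For $|h|\leq\tau/2$ one has $\Phi''(t+h)\leq2\Phi''(t)$, so Taylor's formula gives:
\begin{equation}\label{eq.Phi2}
\Phi(t+h)\leq\Phi(t)+\Phi'(t)h+\frac{\kappa h^2}{|t|+\tau}\qquad\text{for }|h|\leq\tau/2.
\end{equation}
For $f\in\mathcal{K}$ we define a modified energy by
$$
\calG(f):=\inf_{u\in S(f)}\int_QZ(\nabla u,f),\qquad Z(A,t):=\max\{W(A)-\Phi(t),\;2W(A)-\Lambda\}.
$$
The second term in the maximum takes over for large gradients, where Proposition~\ref{prop.gain} gives no information.

\begin{claim}\label{cl.step}
Let $f\in\mathcal{K}$, and put $\sigma:=\delta(\chi-|f|)$ and $f_j:=f+\sigma\,\omega(j\,\cdot)$. Then $f_j\in\mathcal{K}$, and one has:
$$
\lim_j\int_Qf_j^2=\int_Qf^2+\int_Q\sigma^2,\qquad\liminf_j\calG(f_j)\geq\calG(f).
$$
\end{claim}

The first two assertions follow from $\delta\|\omega\|_\infty\leq1$ and Proposition~\ref{prop.gain}(a). For the last one we may assume that the lower limit is not $+\infty$. Along a subsequence, choose $u_j\in S(f_j)$ of mean zero such that $\int_QZ(\nabla u_j,f_j)$ converges to this lower limit. Since $Z\geq2W-\Lambda$, we may also assume that $u_j\rightharpoonup u$ in $W^{1,s}(Q,\R^N)$. By (J1) we have $u\in S(f)$. By (J2) we have $\det\nabla u=f$ and $\det\nabla u_j=f_j$ a.e., so \eqref{eq.osc} holds.

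Let $E$ be the set where $Z(\nabla u,f)=W(\nabla u)-\Phi(f)$. On $E$ we have $W(\nabla u)\leq\Lambda$, and hence $|\nabla u|\leq M$. Proposition~\ref{prop.gain}(b) gives:
$$
\liminf_j\int_EW(\nabla u_j)\geq\int_EW(\nabla u)+\kappa\int_E\frac{\sigma^2}{|f|+\tau},
$$
while \eqref{eq.Phi2} and Proposition~\ref{prop.gain}(a) give:
$$
\limsup_j\int_E\Phi(f_j)\leq\int_E\Phi(f)+\kappa\int_E\frac{\sigma^2}{|f|+\tau}.
$$
Subtracting, we get $\liminf_j\int_EZ(\nabla u_j,f_j)\geq\int_EZ(\nabla u,f)$. On the complement of $E$, the convexity of $W$ yields:
$$
\liminf_j\int_{Q\setminus E}Z(\nabla u_j,f_j)\geq\int_{Q\setminus E}\big(2W(\nabla u)-\Lambda\big)=\int_{Q\setminus E}Z(\nabla u,f).
$$
Adding the two inequalities proves the claim.

\smallskip

We now iterate, starting from $f^{(0)}:=0$. Since $Z(A,0)\geq W(A)\geq1$, we have $\calG(f^{(0)})>0$. Applying Claim~\ref{cl.step} repeatedly, with $j$ large at each step, we obtain $f^{(k)}\in\mathcal{K}$ such that $\calG(f^{(k)})>0$ and
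$$
\int_Q|f^{(k+1)}|^2\geq\int_Q|f^{(k)}|^2+\frac{\delta^2}2\int_Q\big(\chi-|f^{(k)}|\big)^2.
$$
The left side is bounded by $\int\chi^2$, so $|f^{(k)}|\to\chi$ in $L^2$. By \eqref{eq.Phi1} we have $Z(A,t)\leq2W(A)-\Lambda t^2$ for $|t|\leq1$. Thus $\calG(f^{(k)})>0$ implies $2\calE^s_Q(f^{(k)})\geq\Lambda\int|f^{(k)}|^2$. Letting $k\to\infty$, we get:
$$
\sup_{f\in\mathcal{K}}\calE^s_Q(f)\geq\frac\Lambda2\int_Q\chi^2.
$$
Since $\Lambda$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Data without solutions}
Recall that a bounded function $a$ with zero integral, supported in a cube $R$, satisfies
\begin{equation}\label{eq.atom}
\|a\|_{\calH^p}\leq C\|a\|_\infty|R|^{1/p},\qquad N/(N+1)<p<\infty,
\end{equation}
and that such functions are dense in $\calH^p(\R^N)$; see \cite[Chapter~III]{St2} for $p\leq1$.

\begin{proof}[Proof of Theorem~\ref{thm.one}]
To prove (i), choose disjoint open cubes $Q_k\subseteq Q:=(0,1)^N$ and exponents $s_k>s_*$ decreasing to $s_*$. Proposition~\ref{prop.blowup} provides $f_k\in C_c(Q_k)$ with $|f_k|\leq1/k$ and $\calE^{s_k}_{Q_k}(f_k)\geq k$. The supports being disjoint, the series $\sum_kf_k$ converges uniformly. Add to its sum a continuous function with compact support outside $\overline Q$, so as to obtain a function $f$ with zero integral. Given $s>s_*$, we have $\calE^s_Q(f)\geq\calE^{s_k}_{Q_k}(f_k)\geq k$ for all large $k$. Hence there is no solution in $W^{1,s}(Q,\R^N)$. By \eqref{eq.atom}, $f$ belongs to every $\calH^p(\R^N)$ under consideration.

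To prove (ii), it suffices to show that each of the sets
$$
\mathcal{F}:=\{f\in\calH^p(\R^N):\calE^s_Q(f)\leq l\}
$$
is nowhere dense, where $Q$ is a cube with rational vertices, $s>s_*$ is rational and $l$ is an integer. By Remark~\ref{rmk.lsc}, $\mathcal{F}$ is closed. Let $f_0$ be bounded, with compact support and zero integral. Take a small cube $Q'\subseteq Q$ and an adjacent cube $Q''$ of the same size. By Proposition~\ref{prop.blowup} there is $f'\in C_c(Q')$ with $|f'|\leq1$ and $\calE^s_{Q'}(f')>l$. Put
$$
a:=(f'-f_0)\one_{Q'}-c\one_{Q''},
$$
where the constant $c$ is chosen so that $\int a=0$. Since $f_0+a=f'$ on $Q'$, we have $f_0+a\notin\mathcal{F}$. On the other hand $|a|\leq1+\|f_0\|_\infty$, so \eqref{eq.atom} shows that $\|a\|_{\calH^p}$ tends to $0$ with $|Q'|$. The complement of $\mathcal{F}$ is therefore dense.
\end{proof}

\begin{remark}
The function $f$ of Theorem~\ref{thm.one}(i) also lies outside the range of other quantities from compensated compactness. The Monge--Amp\`ere equation $\det\nabla^2w=f$ has no solution $w\in W^{2,N}_{loc}(\R^N)$, since $u=\nabla w$ would solve \eqref{eq.J}. For $N=2$, the function $f$ is not the scalar product of a divergence-free and a curl-free field in $L^2_{loc}(\R^2,\R^2)$, since such a product is a Jacobian.
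\end{remark}

\section{Divergence-type equations associated to folding maps}\label{sec.fold}

In this section we fix $q\in(N,\infty)$, and $\Omega$ is a bounded open subset of $\R^N$. All constants depend only on $N$ and $q$ unless otherwise stated. In particular they do not depend on $\Omega$.

\subsection{Basic definitions; localization and truncation}

\begin{definition}
Let $Y(\Omega)$ be the space of continuous maps $w\in W^{1,q}(\R^N,\R^N)$ which vanish outside $\Omega$, with the norm $\|\nabla w\|_q$. Let $X(\Omega):=\diver Y(\Omega)$, with the norm
$$
\|g\|_{X(\Omega)}:=\inf\{\|\nabla w\|_q:w\in Y(\Omega),\ \diver w=g\}.
$$
\end{definition}

Both are Banach spaces, reduced to $\{0\}$ if $\Omega$ is empty, and $X(\Omega)$ embeds continuously in $L^q$. If $w\in Y(\Omega)$, then $\nabla w=0$ a.e.\ outside $\Omega$. If $\Omega\subseteq\Omega'$, the inclusion $X(\Omega)\subseteq X(\Omega')$ has norm at most $1$.

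We use Bogovski\u{\i}'s theorem \cite{Bo} in the following form. If $P$ is a bounded convex open set, then $X(P)$ is the space $L^q_\#(P)$ of functions in $L^q(P)$ with zero integral, and $\|g\|_{X(P)}\leq C_P\|g\|_q$. The constant $C_P$ is invariant under translations and dilations of $P$.

Let $\calW$ be the Whitney decomposition of $\Omega$ into dyadic cubes \cite[Chapter~VI]{St1}. For $Q\in\calW$, let $x_Q$ be its center and $Q^*\subseteq\Omega$ the concentric open cube of side $\frac98\ell(Q)$. On $Q^*$, the function $d:=\dist(\cdot,\R^N\setminus\Omega)$ is comparable to $\ell(Q)$. We call $Q$ and $R$ \emph{neighbors} if $Q^*\cap R^*\neq\emptyset$. Neighbors have comparable sides, and each cube has a bounded number of them. Consequently, if $w_Q\in Y(Q^*)$ and the right side below is finite, then $\sum_Qw_Q$ converges in $Y(\Omega)$ and
\begin{equation}\label{eq.sum}
\Big\|\nabla\sum_Qw_Q\Big\|_q^q\leq C\sum_Q\|\nabla w_Q\|_q^q.
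\end{equation}

Fix a partition of unity $\varphi_Q\in\calD(Q^*)$ on $\Omega$, with $0\leq\varphi_Q\leq1$ and $|\nabla\varphi_Q|\leq C/\ell(Q)$. For $w\in Y(\Omega)$ and $N<t\leq q$, Morrey's inequality gives:
\begin{equation}\label{eq.morrey}
|w(x)-w(y)|\leq C_t|x-y|\,\big(\calM(|\nabla w|^t)(x)\big)^{1/t}\qquad\text{for all }x,y\in\R^N.
\end{equation}
Take $t=(N+q)/2$, and let $y$ be a point outside $\Omega$ nearest to $x$. The maximal theorem then yields Hardy's inequality $\|w/d\|_{L^q(\Omega)}\leq C\|\nabla w\|_q$, and hence:
\begin{equation}\label{eq.loc}
\sum_Q\|\nabla(\varphi_Qw)\|_q^q\leq C\|\nabla w\|_q^q.
\end{equation}

\begin{lemma}\label{lem.det}
Let $w^i$ be a component of $w\in Y(\Omega)$, and let $a^2,\dots,a^N$ be Lipschitz functions on $\R^N$. Then $g:=\det(\nabla w^i,\nabla a^2,\dots,\nabla a^N)$ belongs to $X(\Omega)$, and
$$
\|g\|_{X(\Omega)}\leq C\|\nabla w\|_q\prod_{k=2}^N\|\nabla a^k\|_\infty.
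$$
\end{lemma}

\begin{proof}
We have $g=\sum_Qg_Q$ a.e., where $g_Q:=\det(\nabla(\varphi_Qw^i),\nabla a^2,\dots,\nabla a^N)$. By Piola's identity, $g_Q\in L^q_\#(Q^*)$. We solve $\diver w_Q=g_Q$ in $Y(Q^*)$ by Bogovski\u{\i}'s theorem, and conclude with \eqref{eq.sum} and \eqref{eq.loc}.
\end{proof}

\begin{lemma}\label{lem.trunc}
Given $w\in Y(\Omega)$ and $\lambda>0$, there exist an open set $G\subseteq\Omega$ and $\psi\in Y(\Omega)$ such that $w-\psi\in Y(G)$ and
$$
\|\nabla\psi\|_\infty\leq\lambda,\qquad\|\nabla\psi\|_q\leq C\|\nabla w\|_q,\qquad|G|\leq C\lambda^{-q}\|\nabla w\|_q^q.
$$
\end{lemma}

\begin{proof}
Let $G:=\{x\in\Omega:\calM(|\nabla w|^q)(x)>(c\lambda)^q\}$, where $c>0$ is a small constant. This set is open, and the bound for $|G|$ is the weak type maximal inequality. By \eqref{eq.morrey} with $t=q$, and because $w=0$ outside $\Omega$, the restriction of $w$ to $\R^N\setminus G$ is $Cc\lambda$-Lipschitz. For small $c$ it has a Lipschitz extension $\psi$ with $\|\nabla\psi\|_\infty\leq\lambda$. Finally $\|\nabla\psi\|_q^q\leq\|\nabla w\|_q^q+\lambda^q|G|$.
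\end{proof}

\subsection{An elliptic system in an arbitrary open set}
The Jacobian of a map in $Y(\Omega)$ has zero integral, so it cannot keep a strict sign. It can nevertheless stay away from $0$ in $\Omega$ if the map is folded along hyperplanes. We show that such folds do not obstruct the solvability of \eqref{eq.divL}.

\begin{proposition}\label{prop.fold}
There exists $\Theta\in Y(\Omega)$, with $\|\nabla\Theta\|_\infty\leq1$, such that for every $g\in X(\Omega)$ the equation
$$
D_\Theta b:=\cof\nabla\Theta:\nabla b=g
$$
has a solution $b\in Y(\Omega)$ with $\|\nabla b\|_q\leq C\|g\|_{X(\Omega)}$.
\end{proposition}

\begin{proof}
Fix a continuous map $\Psi:\R^N\to\R^N$ which is piecewise affine with finitely many pieces, equals the identity on $[-\frac12,\frac12]^N$, and has compact support in $(-\frac9{16},\frac9{16})^N$. It can be obtained by affine interpolation on a triangulation of the grid $\frac1{32}\Z^N$. Let $\mathcal{A}$ be the finite set of values of $\nabla\Psi$; it contains $0$ and the identity matrix.

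There are $n=n(N)$ and a coloring $c:\calW\to\{1,\dots,n\}$ in which distinct neighbors have distinct colors. Consider the tuples $(A_1,\dots,A_n)\in\mathcal{A}^n$ in which at least one entry is the identity. For each of them, the homogeneous polynomial $t\mapsto\det(\sum_it_iA_i)$ takes the value $1$ at a vector of the canonical basis of $\R^n$, so it is not zero. We can therefore fix $t\in\R^n$, depending only on $N$, such that all the matrices $\sum_it_iA_i$ are invertible and have norm at most $1$. Define
$$
\Theta(x):=\sum_{Q\in\calW}t_{c(Q)}\,\ell(Q)\,\Psi\Big(\frac{x-x_Q}{\ell(Q)}\Big).
$$
By \eqref{eq.sum} we have $\Theta\in Y(\Omega)$. At almost every point of $\Omega$, the gradient $\nabla\Theta$ is one of the matrices just considered.

\begin{claim}\label{cl.local}
For $Q\in\calW$ and $g\in L^q_\#(Q^*)$, there is $b\in Y(Q^*)$ with $D_\Theta b=g$ and $\|\nabla b\|_q\leq C\|g\|_q$.
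\end{claim}

By Piola's identity, $D_\Theta$ maps $Y(Q^*)$ boundedly into $L^q_\#(Q^*)$. We first show that it is onto. Cut $Q^*$ by finitely many hyperplanes into convex open polytopes $P_1,\dots,P_l$, so that $\cof\nabla\Theta$ is a constant invertible matrix $S_i$ on each $P_i$. On $P_i$ we have $D_\Theta b=\diver(S_i^Tb)$. By Bogovski\u{\i}'s theorem, the range of $D_\Theta$ contains every function in $L^q(Q^*)$ whose integral over each $P_i$ is zero.

Suppose next that $P_i$ and $P_j$ share a facet, and let $\nu$ be the outer unit normal of $P_i$ there. Take $b:=\varphi\,S_i\nu$, where $\varphi\geq0$ is a bump function on a small ball centered at a relative interior point of the facet. Then
$$
\int_{P_i}D_\Theta b=|S_i\nu|^2\int_{\partial P_i}\varphi>0.
$$
The integral over $P_j$ is the opposite number, and the integrals over the other polytopes vanish. Any two polytopes are joined by a chain of polytopes sharing facets. Hence the vector $(\int_{P_i}D_\Theta b)_{i}$ can be any vector of $\R^l$ with zero sum, and $D_\Theta$ is onto.

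The open mapping theorem now gives the estimate, with a constant which is invariant under translations and dilations. The neighbors of $Q$ are dyadic cubes of comparable size. So, once $Q$ is rescaled to the unit cube, their positions and colors range over a finite list depending only on $N$. The same is then true of $\nabla\Theta$ on $Q^*$, and the constant is uniform. This proves the claim.

\smallskip

Finally let $g=\diver w$, where $w\in Y(\Omega)$ and $\|\nabla w\|_q\leq2\|g\|_{X(\Omega)}$. Use Claim~\ref{cl.local} to solve $D_\Theta b_Q=\diver(\varphi_Qw)$ in $Y(Q^*)$. By \eqref{eq.sum} and \eqref{eq.loc}, the map $b:=\sum_Qb_Q$ has the required properties.
\end{proof}

\section{Towards Theorem~\ref{thm.two}}\label{sec.two}

\subsection{Solving the equation outside a small set}
We keep the conventions of Section~\ref{sec.fold}. Near the map $\Theta$, the nonlinear equation has a Lipschitz solution up to an error carried by a set of controlled measure.

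\begin{lemma}\label{lem.newton}
There exists $\epsilon=\epsilon(N,q)\in(0,1)$ with the following property. Let $\Theta$ be given by Proposition~\ref{prop.fold}, let $a:\R^N\to\R^N$ be Lipschitz with $\|\nabla a\|_\infty\leq\epsilon$, and let $g\in X(\Omega)$. Then there exist $\phi\in Y(\Omega)$ with $\|\nabla\phi\|_\infty\leq\epsilon$, an open set $G\subseteq\Omega$ and $h\in X(G)$ such that
$$
J(\Theta+a+\phi)=J(\Theta+a)+g-h,\qquad|G|+\|h\|_{X(G)}^q\leq C\|g\|_{X(\Omega)}^q.
$$
\end{lemma}

\begin{proof}
Let $z$ be a Lipschitz map and $\psi\in Y(\Omega)$, with both gradients bounded by $2\epsilon$. Put
$$
R(z,\psi):=J(\Theta+z+\psi)-J(\Theta+z)-D_\Theta\psi.
$$
Expanding by rows, we see that $R(z,\psi)$ is a sum of determinants, each having one row from $\nabla\psi$ and another row from $\nabla z$ or $\nabla\psi$. Lemma~\ref{lem.det} thus gives, with $C$ independent of $\epsilon$:
\begin{equation}\label{eq.R}
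\|R(z,\psi)\|_{X(\Omega)}\leq C\epsilon\|\nabla\psi\|_q.
\end{equation}

Start from $g_0:=g$ and $z_0:=a$. Given $g_i$ and $z_i$, solve $D_\Theta b_i=g_i$ by Proposition~\ref{prop.fold}. Apply Lemma~\ref{lem.trunc} to $b_i$ with $\lambda=2^{-i-1}\epsilon$, and call $G_i$ and $\psi_i$ the resulting set and map. Then let
$$
z_{i+1}:=z_i+\psi_i,\qquad g_{i+1}:=-R(z_i,\psi_i).
$$
We have $\|\nabla z_i\|_\infty\leq2\epsilon$ for all $i$, so \eqref{eq.R} yields $\|g_{i+1}\|_{X(\Omega)}\leq C\epsilon\|g_i\|_{X(\Omega)}$. Fix $\epsilon$ so that $C\epsilon\leq1/4$. It follows that
\begin{equation}\label{eq.decay}
\|\nabla b_i\|_q+\|\nabla\psi_i\|_q\leq C4^{-i}\|g\|_{X(\Omega)},\qquad|G_i|\leq C2^{-iq}\|g\|_{X(\Omega)}^q.
\end{equation}
By construction we also have:
\begin{equation}\label{eq.tele}
J(\Theta+z_{i+1})-J(\Theta+z_i)=g_i-g_{i+1}-D_\Theta(b_i-\psi_i).
\end{equation}

Define $\phi:=\sum_i\psi_i$, $G:=\bigcup_iG_i$ and $h:=\sum_iD_\Theta(b_i-\psi_i)$. The first series converges in $W^{1,\infty}$, and $\|\nabla\phi\|_\infty\leq\epsilon$. Since $b_i-\psi_i\in Y(G)$, we can apply Lemma~\ref{lem.det} in the open set $G$. With \eqref{eq.decay}, it shows that the last series converges in $X(G)$, and that $G$ and $h$ satisfy the stated bound. Summing \eqref{eq.tele} over $i$ gives the equation.
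\end{proof}

\subsection{Removing the error}
We correct the error by folding again on the set $G$, with a larger slope. The datum is split according to the same sequence of slopes, by Lemma~\ref{lem.levels} in the Appendix.

\begin{proof}[Proof of Theorem~\ref{thm.two}]
Put $r:=Np>s_*$ and $q:=2r>N$. Changing the sign of one component of $v$ changes the sign of $Jv$, so it suffices to write $f=Ju-Jv$. Let $K\geq3/\epsilon$ be a constant to be fixed below, in terms of $N$ and $p$ only.

Consider first one of the approximations $\tilde f=\sum_kf_k$ of $f$ given by Lemma~\ref{lem.levels}, with the associated open sets $U_k$. Choose $k_0$ such that $U_k=\emptyset$ for $k\leq k_0$. For $k\geq k_0$ we construct Lipschitz maps $u_k,v_k$, bounded open sets $G_k$ and functions $h_k\in X(G_k)$ such that
\begin{equation}\label{eq.ind}
Ju_k-Jv_k=\sum_{l\leq k}f_l-K^{kN}h_k,\qquad\|\nabla u_k\|_\infty\leq3K^k,\quad\|\nabla v_k\|_\infty\leq3K^k.
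\end{equation}
We measure the error by $\gamma_k:=|G_k|+\|h_k\|_{X(G_k)}^q$. For $k=k_0$ all the functions are zero and $G_{k_0}=\emptyset$.

Assume that step $k-1$ has been carried out. Let $\Omega_k:=U_k\cup G_{k-1}$, and let $\Theta$ be the map associated to $\Omega_k$ by Proposition~\ref{prop.fold}. The maps $a:=K^{-k}u_{k-1}$ and $a':=K^{-k}v_{k-1}$ have gradients bounded by $3/K\leq\epsilon$. Consider
$$
T:=\big(J(\Theta+a)-Ja\big)-\big(J(\Theta+a')-Ja'\big).
$$
When we expand by rows, the two terms $J\Theta$ cancel. Each remaining determinant has a row from $\nabla\Theta$, and a row from $\nabla a$ or $\nabla a'$. Since $\|\nabla\Theta\|_q\leq|\Omega_k|^{1/q}$, Lemma~\ref{lem.det} gives:
\begin{equation}\label{eq.T}
\|T\|_{X(\Omega_k)}\leq CK^{-1}|\Omega_k|^{1/q}.
\end{equation}
Apply Lemma~\ref{lem.newton} in $\Omega_k$ to $a$ and
$$
g:=K^{-kN}f_k+K^{-N}h_{k-1}-T.
$$
Call $\phi$, $G_k$ and $h_k$ the objects it provides, and set
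$$
u_k:=u_{k-1}+K^k(\Theta+\phi),\qquad v_k:=v_{k-1}+K^k\Theta.
$$
The gradient bounds in \eqref{eq.ind} are clear. The equation follows from the previous step and from
\begin{align*}
Ju_k-Jv_k&=K^{kN}\big(J(\Theta+a)-J(\Theta+a')+g-h_k\big)\\
&=Ju_{k-1}-Jv_{k-1}+f_k+K^{(k-1)N}h_{k-1}-K^{kN}h_k.
\end{align*}

Let us estimate the errors. By Lemma~\ref{lem.newton}, \eqref{eq.T} and the first inequality in \eqref{eq.levels}, we have:
$$
\gamma_k\leq C\|g\|_{X(\Omega_k)}^q\leq C_2\big(|U_k|+K^{-q}\gamma_{k-1}\big),
$$
where $C_2$ does not depend on $K$. Fix $K$ so large that $C_2K^{-r}\leq1/2$. From here on, constants may depend on $K$. Since $q=2r$, we get
$$
K^{kr}\gamma_k\leq C_2K^{kr}|U_k|+\tfrac12K^{(k-1)r}\gamma_{k-1}.
$$
We sum over $k$, and use the second inequality in \eqref{eq.levels} together with $|\Omega_k|\leq|U_k|+\gamma_{k-1}$. This gives:
\begin{equation}\label{eq.total}
\sum_{k>k_0}K^{kr}\big(\gamma_k+|\Omega_k|\big)\leq C\|f\|_{\calH^p}^p.
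\end{equation}
Almost everywhere one has
$$
|\nabla u_k|+|\nabla v_k|\leq3\sum_{k_0<l\leq k}K^l\one_{\Omega_l}\leq6\Big(\sum_{l>k_0}K^{lr}\one_{\Omega_l}\Big)^{1/r},
$$
so \eqref{eq.total} yields, for some $C_3=C_3(N,p)$:
\begin{equation}\label{eq.bound}
\|\nabla u_k\|_r^N+\|\nabla v_k\|_r^N\leq C_3\|f\|_{\calH^p}.
\end{equation}

\begin{claim}\label{cl.error}
One has $K^{kN}h_k\to0$ in $\calD'(\R^N)$ as $k\to\infty$.
\end{claim}

Write $h_k=\diver w_k$, where $w_k\in Y(G_k)$ and $\|\nabla w_k\|_q\leq2\gamma_k^{1/q}$. The inequalities of H\"older and Sobolev--Gagliardo--Nirenberg give:
$$
\|w_k\|_1\leq C|G_k|^{1/N}\|\nabla w_k\|_1\leq C|G_k|^{\frac1N+1-\frac1q}\|\nabla w_k\|_q\leq C\gamma_k^{1+1/N}.
$$
By \eqref{eq.total} we have $\gamma_k=O(K^{-kr})$, and $r(1+1/N)>N$ because $r>s_*$. Hence $K^{kN}w_k\to0$ in $L^1$, which proves the claim.

\smallskip

Let $\Sigma$ be the set of all distributions $Ju-Jv$, where $u,v\in\dot W^{1,r}$ satisfy the bound \eqref{eq.bound}. We may normalize such maps to have mean zero on the unit ball. Weak compactness and (J1) then show that $\Sigma$ is sequentially closed in $\calD'(\R^N)$. By \eqref{eq.ind} and Claim~\ref{cl.error}, $\Sigma$ contains $\tilde f$. Since $f$ is the limit of a sequence of such approximations, it contains $f$ as well.
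\end{proof}

\section{Appendix}

We prove the decomposition used above, which is a regrouping of the atomic and Calder\'on--Zygmund decompositions.

\begin{lemma}\label{lem.levels}
Let $N/(N+1)<p<\infty$, $N<q<\infty$ and $K\geq2$. Every $f\in\calH^p(\R^N)$ is the limit in $\calD'(\R^N)$ of a sequence of functions of the form $\tilde f=\sum_{k\in\Z}f_k$, where $f_k\in X(U_k)$, the sets $U_k$ are bounded and open, all but finitely many of them are empty, and
\begin{equation}\label{eq.levels}
\|f_k\|_{X(U_k)}\leq CK^{kN}|U_k|^{1/q},\qquad\sum_kK^{kNp}|U_k|\leq CK^{Np}\|f\|_{\calH^p}^p.
\end{equation}
The constant $C$ depends only on $N$, $p$ and $q$.
\end{lemma}

\begin{proof}
We may assume $f\neq0$. We use the $3^N$ shifted dyadic grids
$$
\big\{2^{-j}\big([0,1)^N+z+(-1)^j\theta\big):j\in\Z,\ z\in\Z^N\big\},\qquad\theta\in\{0,\tfrac13,\tfrac23\}^N.
$$
Two cubes of the same grid are nested or disjoint, and every ball lies in a cube of comparable size from one of the grids.

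We first check that $f$ is a limit of finite sums $\tilde f=\sum_Qa_Q$, indexed by cubes of these grids, where
\begin{equation}\label{eq.atoms}
\int a_Q=0,\qquad|a_Q|\leq\lambda_Q\one_Q,\qquad\lambda_Q>0,\qquad\Big\|\sum_Q\lambda_Q\one_Q\Big\|_p\leq C\|f\|_{\calH^p}.
\end{equation}
If $p\leq1$, we take the partial sums of an atomic decomposition of $f$ \cite[Chapter~III, \S2]{St2}. We enlarge the support of each atom to a cube of one of the grids, and merge the terms attached to the same cube. Then $\sum_Q\lambda_Q^p|Q|\leq C\|f\|_{\calH^p}^p$, which implies the last inequality in \eqref{eq.atoms}.

If $p>1$, we approximate $f$ in $L^p$ by finite Haar sums $\tilde f$ with $\|\tilde f\|_p\leq2\|f\|_p$. Such a function is carried by finitely many disjoint dyadic cubes, on each of which it has mean zero and is not identically zero. Select these cubes, and write $\langle\cdot\rangle_Q$ for the mean over $Q$. Whenever $Q$ is selected, select also the maximal dyadic cubes $Q'\subset Q$ with $\langle|\tilde f|\rangle_{Q'}>2\langle|\tilde f|\rangle_Q$, and put
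$$
a_Q:=\big(\tilde f-\langle\tilde f\rangle_Q\big)\one_Q-\sum_{Q'}\big(\tilde f-\langle\tilde f\rangle_{Q'}\big)\one_{Q'},\qquad\lambda_Q:=2^{N+2}\langle|\tilde f|\rangle_Q.
$$
Only finitely many cubes are selected, since $\tilde f$ is a dyadic step function. We have $\tilde f=\sum_Qa_Q$ and $|a_Q|\leq\lambda_Q\one_Q$. The numbers $\lambda_Q$ at least double along a decreasing chain of selected cubes, so $\sum_Q\lambda_Q\one_Q\leq C\calM\tilde f$. The maximal theorem gives \eqref{eq.atoms}.

It remains to group the terms. We may treat each grid separately, and then add the functions $f_k$ and take the union of the sets $U_k$. So assume that all the cubes belong to one grid. Let $F:=\sum_Q\lambda_Q\one_Q$ and $F_Q:=\sum_{R\supseteq Q}\lambda_R$, and define
$$
\mathcal{Q}_k:=\{Q:K^{(k-1)N}<F_Q\leq K^{kN}\},\qquad f_k:=\sum_{Q\in\mathcal{Q}_k}a_Q.
$$
Let $U_k$ be the union of the interiors of the maximal cubes of $\mathcal{Q}_k$. Considering the smallest cube of $\mathcal{Q}_k$ which contains a given point, we see that $|f_k|\leq K^{kN}$. Moreover $f_k$ has zero integral on each maximal cube. Bogovski\u{\i}'s theorem on these disjoint cubes gives the first inequality in \eqref{eq.levels}. Finally $U_k\subseteq\{F>K^{(k-1)N}\}$, and therefore
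$$
\sum_kK^{kNp}\one_{U_k}\leq CK^{Np}F^p.
$$
The second inequality follows by integrating and using \eqref{eq.atoms}.
\end{proof}

\end{document}
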